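\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newcommand{\kk}{{\bm{k}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\co}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\tE}{\widetilde{\mathcal E}}
\newcommand{\GG}{\mathscr G}
\newcommand{\CC}{\mathscr C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bv}{\mathbf v}
\newcommand{\TT}{\mathbf T}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
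\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title[Sen's theorem in characteristic $p$]{Ramification of $F$-isocrystals and Sen's theorem in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded error, the upper ramification filtration on the Galois representation attached to an overconvergent $F$-isocrystal over $\kk((t))$. The result is an equal characteristic form of Sen's theorem, valid for arbitrary rank and arbitrary slopes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We describe the higher ramification groups of those $p$-adic Galois representations of $\kk((t))$ that come from geometry. The answer is read off from the slope grading on a monodromy Lie algebra. It solves a problem posed by Gross \cite{Gross} for $p$-divisible groups, on which earlier work concerns groups of dimension one \cite{Gross,Chai,Phillips} and determinant characters \cite{KM}.

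\subsection{A ramification problem}

Let $\kk$ be an algebraically closed field of characteristic $p$, set $K=\kk((t))$, and let $\GG$ be the absolute Galois group of $K$. The image $\Gamma$ of a $p$-adic representation $\rho$ of $\GG$ carries two filtrations. One is by the upper ramification groups $\rho(\GG^u)$. The other is by the subgroups $\Gamma(n)$ acting trivially modulo $p^n$ on a stable lattice.

Over a local field of characteristic zero with absolute ramification index $e$, Sen \cite{Sen} proved that on inertia the two filtrations agree up to a bounded shift:
\[
\Gamma(n+c)\subset\rho(\GG^{en})\subset\Gamma(n-c).
\]
Nothing of the kind holds for a general representation in characteristic $p$, where the breaks of a $\Z_p$-extension can grow arbitrarily fast. Gross asked for a relation between the two filtrations when $\rho$ comes from a $p$-divisible group over $\kk[[t]]$. We will answer this for all overconvergent $F$-isocrystals.

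\subsection{Monodromy algebras}\label{ss:intro monodromy}

Let $W=W(\kk)$. Let $\E$ be the fraction field of the $p$-adic completion $\co_\E$ of $W((t))$, and let $\E^\dagger\subset\E$ be the subfield of series converging on some annulus $\epsilon\le|t|<1$. Both fields carry the Frobenius lift $\sigma$ with $\sigma(t)=t^p$, and the derivation $\theta=t\,d/dt$.

Fix an \emph{overconvergent $F$-isocrystal} $M$ over $K$. This is a finite dimensional $\E^\dagger$-vector space with a $\sigma$-linear map $\varphi$ whose image spans $M$, and a differential operator $\nabla$ over $\theta$, such that $\nabla\varphi=p\varphi\nabla$. Examples come from $p$-divisible groups over $\kk[[t]]$, from overconvergent $F$-isocrystals on punctured curves, and from the crystalline cohomology of smooth proper varieties over $K$ \cite{KedThesis}.

Embed $\E$ in $\tE=W(\bar K)[1/p]$ by $t\mapsto[t]$. Choose $b\ge1$ so that the slopes of $M\otimes\tE$ lie in $\frac1b\Z$, and put $q=p^b$, $\Phi=\varphi^b$, and $\Q_q=W(\mathbb F_q)[1/p]$. By Dieudonn\'e--Manin,
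\[
V=V(M)=\bigoplus_{\lambda\in\frac1b\Z}V_\lambda(M),\qquad V_\lambda(M)=(M\otimes\tE)^{\Phi=q^\lambda},
\]
is a $\Q_q$-form of $M\otimes\tE$. The endomorphisms of $V$ commuting with $\varphi$ form a $\Q_p$-algebra $B$, a product of matrix rings over division algebras. The Galois action on $\tE$ gives a representation
\[
\rho:\GG\to B^\times
\]
with image $\Gamma$. For a $p$-divisible group this is, up to duality, the representation studied by Gross, and its slope $0$ part is dual to the Tate module.

Let $G\subset\GL(V)$ be the \emph{monodromy group} of $M$. It is the stabilizer of the subspaces $V(N)$, where $N$ runs over the subspaces stable under $\Phi$ and $\nabla$ in direct sums of tensor products of copies of $M$ and $M^\vee$. Its Lie algebra inherits a grading $\g=\bigoplus\g_\lambda$ from $\End(V)$. For $\lambda>0$ define
\[
\h_\lambda=[\g_\lambda,\g_{-\lambda}],\qquad \fa_\lambda=B\cap\h_\lambda .
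\]
Here $\h_\lambda$ is an ideal of $\g_0$, and we will see that $\fa_\lambda$ is a $\Q_p$-form of it.

\subsection{The ramification formula}

Choose $\Z_p$-lattices $\Lambda_\lambda\subset\fa_\lambda$, and for $u\ge1$ set
\[
\Lambda(u)=\sum_{\lambda>0}p^{\lceil\lambda\log_pu\rceil}\Lambda_\lambda .
\]
Thus $\Lambda(u)$ has size about $u^{-\lambda}$ in the direction of $\fa_\lambda$.

\begin{bigtheorem}\label{thmA}
There is a constant $c\ge1$ such that
\[
\exp\Lambda(cu)\subset\rho(\GG^u)\subset\exp\Lambda(u/c)
\]
for all sufficiently large $u$. Moreover
\[
\Lie(\Gamma)=\sum_{\lambda>0}\fa_\lambda=\sum_{0<\lambda\le1}\fa_\lambda .
\]
\end{bigtheorem}

No irreducibility, semisimplicity or ordinariness is assumed. In general several rates occur in the same group. When only one does, the statement takes the shape of Sen's.

\begin{bigcorollary}\label{corB}
The extension of $K$ cut out by $\rho$ is arithmetically profinite: every $\rho(\GG^u)$ is open in $\Gamma$. Suppose that $M$ has exactly two slopes, differing by $\lambda$, or that its slopes are integers and $\lambda=1$. Then there is an integer $c$ such that for all large $n$
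\[
\Gamma(n+c)\subset\rho\big(\GG^{p^{n/\lambda}}\big)\subset\Gamma(n-c).
\]
\end{bigcorollary}

This applies with $\lambda=1$ to every ordinary abelian variety over $K$. The case of elliptic curves goes back to Igusa \cite{Igusa}.

The proof of Theorem \ref{thmA} linearizes the problem at high level. We detect ramification through the poles of the Taylor coefficients of a period matrix, in the spirit of \cite{AS,Xiao}. These poles have logarithmic decay in the sense of \cite{DS,KM}, and passing to their asymptotic tail is a derivation. The tail of the slope filtration is then a tangent vector, which we show spans the relevant quotient of $\g_\lambda$. Too little ramification forces a connection built from this vector to have bounded solutions. By \cite{CT} the connection splits, and the obstruction to splitting is the bracket with $\g_{-\lambda}$.

\subsection{Formal groups and towers of curves}

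Let $\mathscr X$ be a one-dimensional formal group over $\kk[[t]]$ whose special fiber has height $h<\infty$ and whose generic fiber has height $g<h$. Its isocrystal has slopes $0$ and $1/g$, so Corollary \ref{corB} applies. Here $B=M_{h-g}(\Q_p)\times D_g$, with $D_g$ a central division algebra of dimension $g^2$. We can also identify the image.

\begin{bigtheorem}\label{thmC}
If $\End(\mathscr X)=\Z_p$, then
\[
\Lie(\Gamma)=\{(x,y)\in M_{h-g}(\Q_p)\times D_g:\ \mathrm{Tr}(x)+\mathrm{Trd}(y)=0\}.
\]
In particular, the image of $\GG$ on the Tate module is open in $\GL_{h-g}(\Z_p)$.
\end{bigtheorem}

This is the equal characteristic counterpart of a theorem of Serre \cite{SerreFG}. It strengthens the irreducibility of the Tate module proved in \cite{Chai,Phillips}.

For a global application, let $Y$ be a smooth connected curve over $\kk$ carrying an overconvergent $F$-isocrystal with constant Newton polygon. The graded pieces of the slope filtration define a representation of $\pi_1(Y)$, whose image has some dimension $e$. Let $Y_n$ be the smooth projective curve cut out by its reduction modulo $p^n$.

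\begin{bigcorollary}\label{corD}
Assume that the inertia group at some puncture has infinite image. Let $\lambda$ be the least number such that $\fa_\lambda\ne0$ at some puncture. Then the genus of $Y_n$ is bounded above and below by positive multiples of $p^{n(e+1/\lambda)}$.
\end{bigcorollary}

\section{Taylor series and ramification}

No isocrystals appear in this section. We compare the ramification of a Galois representation with the poles of the Taylor coefficients of a period matrix.

\subsection{Poles}

Normalize $\ord(t)=1$ on $\bar K$, and $|p|=1/p$ on $\tE$. Norms of matrices are maxima over their entries. Every $f\in\tE$ has an expansion $f=\sum p^m[f_m]$ with \emph{digits} $f_m\in\bar K$. For $P\ge0$ define
\[
|f|_P=\max\{p^{-m}:\ord(f_m)<-P\},
\]
where an empty maximum is $0$. This is the distance from $f$ to the closed $W(\co_{\bar K})[1/p]$-module of elements whose digits all have order at least $-P$. It is therefore an ultrametric seminorm, at most $|f|$ and nonincreasing in $P$. For $f=\sum a_jt^j\in\E$ it equals $\max_{j<-P}|a_j|$. Splitting each factor into a truncation and a remainder gives the first of the relations
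\begin{equation}\label{product}
|fg|_{P+Q}\le\max\{|f|_P|g|,\ |f||g|_Q\},\qquad |\sigma f|_{pP}=|f|_P .
\end{equation}

Let $\tE^\dagger$ be the field of \emph{overconvergent} elements, those for which $|f|_P$ decays exponentially in $P$. It is dense in $\tE$ and contains $\E^\dagger$. For $\lambda>0$, let $\tE^\lambda$ be the set of $f$ with $|f|_P=O(P^{-\lambda})$. This is a ring by \eqref{product}. It is a field, because $|y^n|_P\le p^{1-n}|y|_{P/n}$ when $|y|<1$.

Let $\E^\ur\subset\tE$ be the completed maximal unramified extension of $\E$, with valuation ring $\co^\ur$. By \'etaleness, the substitution $t\mapsto t(1+Z)$ extends uniquely to a continuous ring homomorphism
\[
\tau:\co^\ur\to\co^\ur[[Z]],\qquad \tau(f)=\sum_{n\ge0}\partial_nf\cdot Z^n,
\]
that is the identity modulo $Z$. Here $\partial_n=\binom{\theta}{n}$. The map $\tau$ commutes with $\GG$, and with $\sigma$ if we set $\sigma(Z)=(1+Z)^p-1$. We write $\sigma_q=\sigma^b$ and
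\[
r_u(f)=\sup_{\gamma\in\GG^u}|\gamma f-f|.
\]

\subsection{From poles to ramification}

\begin{lemma}\label{lem:radius}
If $f\in\co^\ur$ and $0<u<u'$, then $r_{u'}(f)\le\sup_{n\ge1}|\partial_nf|_{nu}$.
\end{lemma}

\begin{proof}
Suppose the right side is at most $p^{-m}$, with $m\ge1$. Let $\mathcal A_m\subset W_m(\bar K)[[Z]]$ be the ring of series for which there is a constant $c$ such that, for every $n$, the digits of the $n$th coefficient have order at least $-nu-c$. It contains the reductions of $\tau(f)$ and $\tau(\co_\E)$, and $\mathcal A_m\to\mathcal A_1$ is surjective with nilpotent kernel.

The $y\in K^\sep$ with $\tau(y)\in\mathcal A_1$ form a Galois extension $K_u/K$. Let $\co_u\subset\co^\ur$ be the corresponding union of finite \'etale $\co_\E$-algebras. By infinitesimal lifting, $\tau$ maps $\co_u$ to $\mathcal A_m$. Subtract from $f$ an element of $\co_u$ with the same reduction, divide by $p$, and induct on $m$. This shows that $f\in\co_u+p^m\co^\ur$. It remains to prove that $\GG^{u'}$ fixes every finite Galois subextension $K'$ of $K_u$.

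Let $y$ be a uniformizer of $K'$, write $t=h(y)$ with $h\in\kk[[Y]]$, and put $z(T)=h(y+T)/t-1$. Consider the homomorphisms $K'\to K'[[T]]$ given by $y\mapsto y+T$, and by $\tau$ followed by $Z\mapsto z(T)$. They agree on $K$ and modulo $T$, so they are equal. Thus
\begin{equation}\label{inverse series}
\tau(y)\big|_{Z=z(T)}=y+T .
\end{equation}
Put $r=(\psi(u')+1)/[K':K]$, where $\psi$ is the Herbrand function of $K'/K$. Then $\ord(\gamma y-y)\ge r$ for $\gamma\in\GG^{u'}$. By Weierstrass preparation, $h(Y)-t$ is a unit times $\prod(Y-y')$, the product being over the conjugates of $y$. The Gauss valuation of $z(T)$ on the disc $\ord(T)\ge r$ is therefore
\[
-1+\sum_{y'}\min\{r,\ord(y-y')\}=u',
\]
by \cite[IV, \S3, Lemma 3]{SerreLF}. Since $\tau(y)$ converges for $\ord(Z)>u$, we may evaluate \eqref{inverse series} at $T=\gamma y-y$. As $z$ vanishes there, $\gamma y=y$.
\end{proof}

\begin{proposition}\label{prop:upper}
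Let $0<\lambda\le1$, and let $\varrho:\GG\to\GL_d(\Z_q)$ be a representation. Suppose $F\in\GL_d(\co^\ur)$ has entries in $\tE^\lambda$ and satisfies $\gamma F=F\varrho(\gamma)$ for all $\gamma\in\GG$. Then every $\partial_nF$ has entries in $\tE^\lambda$, and
\[
\sup_{\gamma\in\GG^u}|\varrho(\gamma)-1|=O(u^{-\lambda}).
\]
\end{proposition}

\begin{proof}
The matrix $A=F\sigma_q(F)^{-1}$ is Galois invariant, so has entries in $\E\cap\tE^\lambda$. Since $\partial_nt^j=\binom jnt^j$, we have $|\partial_nA|_P\le|A|_P$. Set
\[
S=F^{-1}\tau(F),\qquad H=F^{-1}\tau(A)\sigma_q(F).
\]
Both are congruent to $1$ modulo $Z$, and $S=H\sigma_q(S)$. By \eqref{product}, there is a $C$ such that $F$ and all coefficients of $H$ satisfy $|\cdot|_P\le CP^{-\lambda}$ for all $P>0$.

Let $\mathcal I$ be the set of $\sum_{n\ge1}f_nZ^n\in W(\bar K)[[Z]]$ such that $|f_n|_{nP}\le CP^{-\lambda}$ for all $n$ and $P$. It is closed in the $(p,Z)$-adic topology, and is stable under sums and products by \eqref{product}. It is also stable under $\sigma$. Indeed $\sigma(Z)^n\in Z^{pn}+pZ^n\Z[Z]$, we have $|\sigma f_n|_{pnP}=|f_n|_{nP}$, and for $n'\ge n$
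\[
|p\,\sigma f_n|_{n'P}\le p^{-1}|f_n|_{nP/p}\le p^{\lambda-1}CP^{-\lambda}\le CP^{-\lambda}.
\]
As $H\in1+M_d(\mathcal I)$, the convergent product $S=H\sigma_q(H)\sigma_q^2(H)\cdots$ lies there too. Hence $|\partial_nF|_{2nP}\le CP^{-\lambda}$ for all $n\ge1$, and Lemma \ref{lem:radius} gives $r_{3P}(F)\le CP^{-\lambda}$.
\end{proof}

\subsection{From ramification to poles}

\begin{lemma}\label{lem:lifts}
Let $u\ge1$. Every element of $\co_{K^\sep}$ fixed by $\GG^u$ has a lift $f\in\co^\ur$, fixed by $\GG^u$, such that
\[
|\partial_n(t^{-Q}f)|_{Q+P}<p^{\,n-P/4u}
\]
for all integers $n,Q\ge0$ and all $P\ge0$.
\end{lemma}

\begin{proof}
The element lies in a finite Galois extension $K'$ fixed by $\GG^u$. The different of $K'/K$ has order $\mathfrak d\le u+1\le2u$. Let $y$ be a uniformizer of $K'$, and lift its minimal polynomial $\bar h$ to a monic $h\in W[[t]][Y]$. Let $\tilde y\in\co^\ur$ be the root of $h$ lifting $y$, and put $\varpi=[\bar h'(y)]$.

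The series $\sum p^m[a_{m,n}]Z^n$ with $\ord(a_{m,n})\ge-2\mathfrak d(m+n)$ form a closed subring $\mathcal S\subset W(\bar K)[[Z]]$. It contains $W(\co_{\bar K})[[Z]]$, $p/\varpi^2$ and $Z/\varpi^2$. In the equation $\tau(h)(Y)=0$, substitute $Y=[y]+\varpi T$ and divide by $\varpi^2$. The result has the form
\[
T=j_0+j_1T+T^2j_2(T),
\]
with $j_0,j_1\in\varpi^{-2}(p,Z)\mathcal S$ and $j_2\in\mathcal S[T]$. Iteration from $T=0$ converges $(p,Z)$-adically to a solution in $\mathcal S$. By the uniqueness in Hensel's lemma, $\tau(\tilde y)\in\mathcal S$.

Now choose the lift $f$ in $W[[t]][\tilde y]$. Then $t^Q\tau(t^{-Q}f)=(1+Z)^{-Q}\tau(f)$ lies in $\mathcal S$, and the bound follows.
\end{proof}

The point of the next lemma is that $C'$ does not depend on $n$.

\begin{lemma}\label{lem:poles}
Given $C,\lambda>0$, there are $C'>0$ and $\epsilon_0,\epsilon_1,\ldots>0$ with the following property. If $f\in\co^\ur$ satisfies $\max\{|f|_P,r_P(f)\}\le CP^{-\lambda}$ for all large $P$, then for each $n$ and all large $P$
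\[
|\partial_nf|_P\le\max\{C'P^{-\lambda},\ r_{\epsilon_nP}(f)\}.
\]
\end{lemma}

\begin{proof}
Suppose the hypothesis holds for $P\ge P_*$, where $P_*\ge1$ is an integer. Put
\[
w_m=\max\big\{P_*,\lceil(Cp^{m+1})^{1/\lambda}\rceil\big\},\qquad Q_m=w_m+4\sum_{j<m}w_j .
\]
Then $|f|_{w_m}$ and $r_{w_m}(f)$ are at most $p^{-m-1}$. There are a constant $C_1$, depending only on $C$ and $\lambda$, and an $m_0$, depending on $f$, such that $p^{-m}\le C_1Q_m^{-\lambda}$ for $m\ge m_0$.

Fix $n$ and $\epsilon>0$, and let $P$ be large. Put $u_m=\min\{w_m,\epsilon P\}$, and write $r_{\epsilon P}(f)=p^{-m_1}$, allowing $m_1=\infty$. We claim that
\[
f\equiv\sum_{m<m_1}p^mt^{-Q_m}f^{(m)}\pmod{p^{m_1}},
\]
where $f^{(m)}$ is a lift as in Lemma \ref{lem:lifts} for $u=u_m$. Suppose the terms with index $j<m$ have been found, and write their difference from $f$ as $p^mx$. The reduction $\bar x$ is fixed by $\GG^{u_m}$. Since $Q_m-Q_j\ge4(m-j)u_j$, Lemma \ref{lem:lifts} gives $|p^mx|_{Q_m}<p^{-m}$. Thus $t^{Q_m}\bar x$ is integral, and we let $f^{(m)}$ be its lift.

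The remainder contributes at most $p^{-m_1}$ to $|\partial_nf|_P$. Let $T_m$ be the contribution of the $m$th term. If $Q_m>P/2$, then $m\ge m_0$ and
\[
T_m\le p^{-m}\le2^\lambda C_1P^{-\lambda}.
\]
If $Q_m\le P/2$, then $T_m\le p^{\,n-m-P/8u_m}$. For $m<m_0$ this decays exponentially in $P$. For $m\ge m_0$, put $y=P/u_m\ge1/\epsilon$ and use $p^{-m}\le C_1u_m^{-\lambda}$ to obtain
\[
T_m\le C_1\,p^n\,y^\lambda p^{-y/8}\,P^{-\lambda}.
\]
This is at most $P^{-\lambda}$ once $\epsilon$ is small in terms of $n$, $C_1$ and $\lambda$.
\end{proof}

\subsection{Tails}\label{ss:tails}

Fix $\lambda>0$ and a sequence $P_s\to\infty$. Define a seminorm on $\tE^\lambda$ by
\[
\|f\|=\sup_{x>0}\ \limsup_{s\to\infty}\ (xP_s)^\lambda|f|_{xP_s}.
\]
It vanishes on $\tE^\dagger$. Let $\TT$ be the separated completion of $\tE^\lambda$ for this seminorm, and let $\delta:\tE^\lambda\to\TT$ be the natural map. We call $\delta f$ the \emph{tail} of $f$.

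\begin{lemma}\label{lem:derivation}
The action of $\tE^\dagger$ on $\TT$ extends to a structure of Banach space over $\tE$, for which $\delta$ is a derivation. The map $\sigma$ extends to a semilinear operator on $\TT$ with $\|\sigma\xi\|=p^\lambda\|\xi\|$.
\end{lemma}

\begin{proof}
If $a\in\tE^\dagger$ and $0<x'<x$, then \eqref{product} gives
\[
|af|_{xP}\le\max\{|a||f|_{x'P},\ |a|_{(x-x')P}|f|\}.
\]
Letting $P=P_s\to\infty$ and then $x'\to x$ shows that $\|af\|\le|a|\|f\|$. The first assertion follows by density. For $f,g\in\tE^\lambda$ and $a,a'\in\tE^\dagger$, the element
\[
\delta(fg)-a\,\delta g-a'\,\delta f=\delta\big((f-a)(g-a')\big)
\]
has norm at most $2^\lambda\max\{\|f\||g-a'|,\ |f-a|\|g\|\}$, again by \eqref{product}. Letting $a\to f$ and $a'\to g$ gives the Leibniz rule. The last assertion follows from $|\sigma f|_{pP}=|f|_P$.
\end{proof}

\begin{proposition}\label{prop:bounded}
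Keep the hypotheses of Proposition \ref{prop:upper}. Let $\ell$ be a linear form on $M_d(\Q_q)$ such that, for every $x>0$,
\[
\sup_{\gamma\in\GG^{xP_s}}|\ell(\varrho(\gamma)-1)|=o(P_s^{-\lambda}).
\]
Then the elements
\[
\eta_n=\sum_{i+j=n}\ell\big(\partial_i(F^{-1})\cdot\delta(\partial_jF)\big)\in\TT
\]
are bounded independently of $n$.
\end{proposition}

\begin{proof}
We may assume that $\ell$ has norm at most $1$. Choose $C$ so that $|F|_{P/2}\le CP^{-\lambda}$ for all $P$, and $|\varrho(\gamma)-1|\le Cu^{-\lambda}$ for all $\gamma\in\GG^u$. Let $C'$ and $\epsilon_n$ be as in Lemma \ref{lem:poles}.

By Lemma \ref{lem:lifts}, for any $\kappa\in(0,1)$ there is a $J\in M_d(\co^\ur)$ with $|J-F^{-1}|\le\kappa$ such that $J$ is fixed by $\GG^u$ for large $u$, and every $\partial_iJ$ is overconvergent. Put $f=\ell(JF)$. For large $u$ and $\gamma\in\GG^u$,
\[
\gamma f-f=\ell(\varrho(\gamma)-1)+\ell\big((JF-1)(\varrho(\gamma)-1)\big).
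\]
Thus $f$ satisfies the hypothesis of Lemma \ref{lem:poles}, and our assumption on $\ell$ gives
\[
\|\partial_nf\|\le\max\{C',\ \kappa C\epsilon_n^{-\lambda}\}.
\]
On the other hand $\delta(\partial_nf)=\sum_{i+j=n}\ell(\partial_iJ\cdot\delta(\partial_jF))$, and this tends to $\eta_n$ as $\kappa\to0$. Hence $\|\eta_n\|\le C'$.
\end{proof}

\section{Monodromy groups}

We now return to $M$. We construct representations of $G$ that isolate each rate $\lambda$, and compute the tails of their slope $0$ parts.

\subsection{Recollections}

A \emph{$(\Phi,\nabla)$-module} over $\E^\dagger$ or $\E$ is defined as in \S\ref{ss:intro monodromy}, with $\sigma$ and $p$ replaced by $\sigma_q$ and $q$. We only consider those with slopes in $\frac1b\Z$, slope $\lambda$ corresponding to $\Phi=q^\lambda$. The functor $V$ is then an exact faithful tensor functor to graded $\Q_q$-vector spaces with Galois action.

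It identifies the Tannakian category $\CC$ generated by $M$ with the representations of $G$. The grading defines a cocharacter $\nu$ of $G$, acting with weight $b\lambda$ on $V_\lambda$. Its centralizer $L$ has Lie algebra $\g_0$ and contains $\Gamma$. We write $N_\E=N\otimes\E$ and $\widetilde N=N\otimes\tE^\dagger$.

\begin{theorem}\label{thm:inputs}
Let $N$ and $D$ be $(\Phi,\nabla)$-modules over $\E^\dagger$ and $\E$, respectively.
\begin{enumerate}
\item \cite{Katz} There are subobjects $D_{\le\lambda}\subset D$ with $V(D_{\le\lambda})=\bigoplus_{\mu\le\lambda}V_\mu(D)$. If $D$ has a single slope, then $V(D)$ consists of horizontal vectors in $D\otimes\E^\ur$, and every $\GG$-stable subspace of $V(D)$ comes from a subobject.
\item \cite[\S5]{dJ}, \cite[\S5]{KedLMT} The subspaces $\bigoplus_{\mu\ge\lambda}V_\mu(N)\otimes\tE$ are defined over $\tE^\dagger$. The graded pieces of the resulting filtration of $\widetilde N$ are the $V_\lambda(N)\otimes\tE^\dagger$.
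\item \cite[Proposition 8.1]{dJ} The map $\E\otimes_{\E^\dagger}\tE^\dagger\to\tE$ is injective.
\item \cite[Theorem 5.1]{KedFF} The functor $N\mapsto N_\E$ is fully faithful.
\item \cite{Tsuzuki} If $N$ has only the slope $0$, then $\GG$ acts on $V(N)$ through a finite group.
\item \cite[Theorem 4.1]{CT} If the sequence $\binom{\nabla}{n}x$ is bounded for every $x\in D$, then $D$ is a direct sum of subobjects each having a single slope.
\end{enumerate}
\end{theorem}

The hypothesis in (6) says that the solutions of $D$ on the generic disc are bounded.

Splitting the filtration in (2) gives an isomorphism $\widetilde N\cong V(N)\otimes\tE^\dagger$ with components $\pi_\lambda$. After extending scalars to $\tE$, the map $\pi_\lambda$ is the identity on $V_\lambda(N)$ and kills $V_\mu(N)$ for $\mu>\lambda$. Moreover
\begin{equation}\label{triangular}
\pi_\lambda\Phi=q^\lambda\sigma_q\pi_\lambda+\sum_{\mu<\lambda}a_{\lambda\mu}\,\sigma_q\pi_\mu
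\end{equation}
for matrices $a_{\lambda\mu}$ over $\tE^\dagger$.

\begin{lemma}\label{lem:descent}
We have $\h_\lambda=\fa_\lambda\otimes_{\Q_p}\Q_q$.
\end{lemma}

\begin{proof}
If $N$ is one of the subspaces defining $G$, then so is the span of $\varphi(N)$, and it corresponds to $\varphi V(N)$. Hence conjugation by $\varphi$ preserves $\g$, and with it $\h_\lambda$. On degree $0$ endomorphisms this conjugation is a semilinear action of $\mathrm{Gal}(\Q_q/\Q_p)$ with invariants $B$. Now apply Galois descent.
\end{proof}

\subsection{Subobjects over $\E$}

The next lemma is the local form of D'Addezio's parabolicity theorem \cite{DAddezio}, and we follow his argument. See also \cite{Bhatnagar}.

\begin{lemma}\label{lem:parabolic}
Let $N\in\CC$, and let $D\subset N_\E$ be a subobject.
\begin{enumerate}
\item If $V(D)$ is spanned by a vector $w$ that generates $V(N)$ under $G$, then no nonzero $\tE^\dagger$-linear form on $\widetilde N$ kills $w$.
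\item In all cases $V(D)$ is stable under $\g_\mu$ for every $\mu<0$.
\end{enumerate}
Furthermore $G=G^\circ L$.
\end{lemma}

\begin{proof}
For (1), the kernel of $N^\vee\to D^\vee$ is a subobject of $N^\vee$. Its annihilator is a subobject of $N$ whose fiber contains $w$, so the kernel is zero. By Theorem \ref{thm:inputs}(3), the map $N^\vee\otimes\tE^\dagger\to D^\vee\otimes_\E\tE$ is also injective.

For (2), passing to an exterior power reduces us to the case where $V(D)$ is spanned by a single vector $w$, of some degree $\lambda$. We may assume that $w$ generates $V(N)$. As $\pi_\mu(w)=0$ for $\mu<\lambda$, part (1) shows that $N$ has no slopes below $\lambda$. Hence $\g_\mu w=0$ for $\mu<0$.

Finally, the regular representation of $G/G^\circ$ corresponds to an object of slope $0$. By Theorem \ref{thm:inputs}(1) and (4), its $\GG$-invariant vectors are $G$-invariant. So $\Gamma$ is Zariski dense in $G/G^\circ$.
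\end{proof}

The following is a local version of the bound on slope gaps in \cite{KedThesis,DK}.

\begin{lemma}\label{lem:gap}
Suppose $N\in\CC$ has slopes in $\{0\}\cup(1,\infty)$, and $V_0(N)$ generates $V(N)$ under $G$. Then $V(N)=V_0(N)$.
\end{lemma}

\begin{proof}
Every element of a $(\Phi,\nabla)$-module over $\E$ can be written uniquely as $x=\sum_{0\le j<q}t^j\Phi(x_j)$. Put $\Psi x=x_0$. This operator is functorial, and satisfies $\Psi\Phi=1$ and $\Psi\nabla=q\nabla\Psi$. The norm of $\Psi^n$ is at most that of the inverse of the matrix of $\Phi^n$. So if all slopes are less than $-1$, then $q^{-1}\Psi$ is topologically nilpotent.

Let $U=(N_\E)_{\le0}$ and $D=N_\E/U$. The preceding remark applies to $\Hom(D,U)$, on which $1-\Psi$ is therefore invertible. Hence there is a linear section $s:D\to N_\E$ with $\Psi s=s$. Now $\nabla s\in\Hom(D,U)$ is fixed by $q^{-1}\Psi$, so it vanishes. Then $\Phi s-s$ is horizontal and killed by $\Psi$. As $\Phi$ is bijective on horizontal vectors, $\Psi$ is injective on them, and so $\Phi s=s$.

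Thus $U$ is a direct summand of $N_\E$. By Theorem \ref{thm:inputs}(4) the projector is an endomorphism of $N$, so $V_0(N)$ is $G$-stable.
\end{proof}

\subsection{Test objects}\label{ss:test}

Add to $M$ the simple constant isocrystal of slope $1/b$. The new monodromy group lies in $G\times\mathbb G_m$ and surjects onto $G$, and the new representation is $\rho\oplus1$. The spaces $\g_\lambda$ with $\lambda\ne0$ do not change, so neither does the assertion of Theorem \ref{thmA}.

Until the end of \S\ref{ss:rescaling} we may therefore assume that $G$ has a character $\chi$ with $\chi\circ\nu=\mathrm{id}$ and $\chi\circ\rho=1$. Put $\fm=\g_0\cap\ker(d\chi)$. This contains $\Lie(\Gamma)$ and every $\h_\lambda$. Write $\h_{<\lambda}=\sum_{0<\mu<\lambda}\h_\mu$, and define $\h_{\le\lambda}$, $\fa_{<\lambda}$ and $\fa_{\le\lambda}$ in the same way.

\begin{proposition}\label{prop:test}
For every positive $\lambda\in\frac1b\Z$ there is an $N\in\CC$ such that
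\begin{enumerate}
\item $V_0(N)$ generates $V(N)$ under $G$,
\item the slopes of $N$ lie in $\{0\}\cup[\lambda,\infty)$,
\item the kernel of $\fm\to\End(V_0(N))$ is $\h_{<\lambda}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\fn_+$ be the Lie algebra generated by the $\g_\mu$ with $0<\mu<\lambda$. The space
\[
\fn=\g_{<0}\oplus\h_{<\lambda}\oplus\fn_+
\]
is stable under bracketing with these $\g_\mu$, and hence with $\fn_+$. Its first two summands form a subalgebra. So $\fn$ is the Lie algebra generated by the $\g_\mu$ with $\mu<\lambda$ and $\mu\ne0$. These consist of nilpotent elements, so $\fn=\Lie(R)$ for a connected subgroup $R\subset G$ that is generated by unipotent groups and normalized by $L$. Note that $\Lie(LR/R)=\g_0/\h_{<\lambda}$.

Choose a faithful representation of $LR/R$ with a trivial summand. As a representation of $LR$, it is a subquotient $S_2/S_1$ of a representation $Y$ of $G$. Then
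\[
S=(S_2/S_1)\otimes\det(S_1)\subset Y'={\textstyle\bigwedge}^{1+\dim S_1}Y
\]
is an $LR$-stable subspace. The group $R$ has no characters, so $S$ is again a faithful representation of $LR/R$. Its weight spaces $S^{(j)}$ for $\nu$ are $LR$-stable. Hence
\[
S'=\bigoplus_jS^{(j)}\otimes\chi^{-j}\subset\bigoplus_jY'\otimes\chi^{-j}
\]
is $LR$-stable, lies in degree $0$, and is isomorphic to $S$ as an $\fm$-module.

Let $V(N)$ be the representation of $G$ generated by $S'$. Since $G=G^\circ L$, it is generated by $S'$ under $\g$. The subalgebra $\Lie(LR)$ preserves $S'$ and contains $\g_\mu$ for all $\mu<\lambda$. By Poincar\'e--Birkhoff--Witt, $V(N)$ is the sum of $S'$ and of terms of degree at least $\lambda$.
\end{proof}

\subsection{The tail of the slope filtration}

Fix $\lambda>0$ in $\frac1b\Z$, and let $\delta$ be as in \S\ref{ss:tails}. For $N\in\CC$ it induces a map
\[
\delta:N\otimes_{\E^\dagger}\tE^\lambda\to N\otimes_{\E^\dagger}\TT=V(N)\otimes_{\Q_q}\TT .
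\]

\begin{proposition}\label{prop:tail}
Suppose the slopes of $N\in\CC$ lie in $\{0\}\cup[\lambda,\infty)$. Let $\bv=(v_1,\dots,v_d)$ be a basis of $V_0(N)$, viewed as an element of $V(N^d)$. Choose $X_1,\dots,X_e\in\g_\lambda$ so that the $X_j\bv$ form a basis of $\g_\lambda\bv$. Then $\bv\in N^d\otimes\tE^\lambda$, and
\[
\delta\bv=\sum_jX_j\bv\otimes\xi_j
\]
for elements $\xi_j\in\TT$ that are linearly independent over $\tE$.
\end{proposition}

\begin{proof}
Let $v\in V_0(N)$. The component $\pi_0(v)=v$ is constant. For $\mu\ge\lambda$, \eqref{triangular} gives
\[
\pi_\mu(v)=\sum_{n\ge0}q^{\mu n}\sigma_q^n(a),\qquad a=\sum_{\mu'<\mu}a_{\mu\mu'}\,\sigma_q\pi_{\mu'}(v).
\]
By induction on $\mu$ we may assume that $|a|_P\le CP^{-\lambda}$ for all $P>0$. Then
\[
|q^{\mu n}\sigma_q^n(a)|_P=q^{-\mu n}|a|_{P/q^n}\le CP^{-\lambda},
\]
and so $v\in N\otimes\tE^\lambda$.

The element $\delta\bv$ is fixed by $\Phi\otimes\sigma_q$. On $V_\mu(N^d)\otimes\TT$ this operator multiplies norms by $q^{\lambda-\mu}$. Hence $\delta\bv$ lies in $V_\lambda(N^d)\otimes\TT$.

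The ideal of the orbit $G\bv$ is a union of finite dimensional representations of $G$, that is, of objects of $\CC$. After extending scalars to $\tE$, it is therefore spanned by polynomials $f$ on $N^d$ with coefficients in $\E^\dagger$. Applying the derivation $\delta$ to $f(\bv)=0$ gives $df_\bv(\delta\bv)=0$. So $\delta\bv$ lies in the tangent space $\g\bv\otimes\TT$. This proves the stated formula, with $q^\lambda\sigma_q\xi_j=\xi_j$.

Suppose the $\xi_j$ are dependent, and take a shortest relation $\sum c_j\xi_j=0$ in which some $c_j$ equals $1$. Applying $q^\lambda\sigma_q$ and subtracting shows that all $c_j$ lie in $\Q_q$. Put $w=v_1\wedge\dots\wedge v_d$, and let $N'\subset\bigwedge^dN$ be the subobject that it generates. The Leibniz rule gives $\delta w=\sum X_jw\otimes\xi_j$. The vectors $X_jw$ are independent, because
\[
\Hom(V_0(N),V_\lambda(N))\to V_\lambda\big({\textstyle\bigwedge}^dN\big),\qquad X\mapsto Xw,
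\]
is injective. So there is a nonzero linear form $\alpha$ on $V_\lambda(N')$ with $\alpha(X_jw)=c_j$.

Set $x=\alpha\pi_\lambda(w)\in\tE^\lambda$. Then $\delta x=\sum c_j\xi_j=0$. The only slope of $N'$ below $\lambda$ is $0$, so \eqref{triangular} shows that $a=x-q^\lambda\sigma_q(x)$ is overconvergent. For every $P>0$ we have $|x|_P\le q^\lambda\max\{|x|_{qP},|a|_{qP}\}$. Iterating,
\[
P^\lambda|x|_P\le\max\Big\{(q^nP)^\lambda|x|_{q^nP},\ \sup_{P'\ge P}P'^\lambda|a|_{P'}\Big\}
\]
for all $n$. Choose $n$ with $P_s\le q^nP<qP_s$. The first term is then at most $q^\lambda P_s^\lambda|x|_{P_s}$, which tends to $0$ with $s$ because $\|x\|=0$. Hence $x$ is overconvergent.

Identify $V_0(N')=\Q_qw$ with $\Q_q$. Then $\alpha\pi_\lambda-x\pi_0$ is a nonzero $\tE^\dagger$-linear form on $\widetilde N'$ that kills $w$. This contradicts Lemma \ref{lem:parabolic}(1), applied to $D=(N'_\E)_{\le0}$.
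\end{proof}

\section{The ramification filtration}

We bound the ramification groups from above and from below, one rate at a time, and then combine the bounds. The groups $\rho(\GG^u)$ shrink to the identity, because the $\GG^u$ are compact with trivial intersection. In particular $\log\rho(\GG^u)$ is defined for large $u$.

\subsection{Upper bounds}\label{ss:upper}

Let $0<\lambda\le1$ lie in $\frac1b\Z$, let $N$ be as in Proposition \ref{prop:test}, and put $U=(N_\E)_{\le0}$. Choose a basis $\bv$ of a $\GG$-stable lattice in $V_0(N)$, and write $\gamma\bv=\bv\varrho(\gamma)$.

The $\co^\ur$-span of $\bv$ descends to an $\co_\E$-lattice in $U$. Take a basis of the dual lattice, lift it to $N_\E^\vee$, and approximate it by elements $\alpha_1,\dots,\alpha_d\in N^\vee$. We obtain a matrix
\[
F=\alpha(\bv)=(\alpha_i(v_j))\in\GL_d(\co^\ur)
\]
with $\gamma F=F\varrho(\gamma)$. Its entries lie in $\tE^\lambda$ by Proposition \ref{prop:tail}.

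\begin{proposition}\label{prop:above}
For $0<\lambda\le1$ and $\gamma\in\GG^u$, the distance from $\log\rho(\gamma)$ to $\h_{<\lambda}$ is $O(u^{-\lambda})$. Moreover, $\fa_{\le1}$ contains $\Lie(\Gamma)$ and every $\fa_\mu$.
\end{proposition}

\begin{proof}
The injection $\fm/\h_{<\lambda}\to\End(V_0(N))$ sends $\log\rho(\gamma)$ to $\log\varrho(\gamma)$, so the first claim follows from Proposition \ref{prop:upper}.

For the second, take the test object for $1+1/b$. By Lemma \ref{lem:gap} it has only the slope $0$. Every $\g_\mu$ with $\mu\ne0$ therefore acts trivially on it, and so does $\Lie(\Gamma)$ by Theorem \ref{thm:inputs}(5). Thus $\Lie(\Gamma)$ and the $\h_\mu$ lie in $\h_{\le1}$. Now use Lemma \ref{lem:descent}.
\end{proof}

\subsection{Lower bounds}

\begin{proposition}\label{prop:below}
Let $0<\lambda\le1$ lie in $\frac1b\Z$, and let $\fb\subset\fm$ be a $\GG$-stable $\Q_q$-subspace containing $\h_{<\lambda}$. Let $\epsilon(u)$ be the largest distance from an element of $\log\rho(\GG^u)$ to $\fb$. If
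\[
\liminf_{u\to\infty}u^\lambda\epsilon(u)=0,
\]
then $\h_\lambda\subset\fb$.
\end{proposition}

\begin{proof}
Choose $u_s\to\infty$ with $u_s^\lambda\epsilon(u_s)\to0$. Then choose $P_s$ so that $P_s/u_s\to\infty$, slowly enough that $P_s^\lambda\epsilon(u_s)\to0$. Use this sequence to define $\delta$, and keep the notation of \S\ref{ss:upper}.

Write $V_\mu=V_\mu(N)$. Let $\bar\fb\subset\End(V_0)=M_d(\Q_q)$ and $\bar\g_\lambda\subset\Hom(V_0,V_\lambda)$ be the images of $\fb$ and $\g_\lambda$. Both are $\GG$-stable. By Theorem \ref{thm:inputs}(1) there are subobjects $\mathcal B\subset\mathcal X\subset\Hom(U,N_\E)$ with
\[
V(\mathcal B)=\bar\fb,\qquad V(\mathcal X)=\End(V_0)\oplus\bar\g_\lambda .
\]
We will show that $D=(\mathcal X/\mathcal B)^\vee$ satisfies the hypothesis of Theorem \ref{thm:inputs}(6).

Let $\ell$ be a linear form on $\End(V_0)$ that kills $\bar\fb$. For $\gamma\in\GG^{xP_s}$ and large $s$, Proposition \ref{prop:upper} gives
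\[
|\varrho(\gamma)-1-\log\varrho(\gamma)|=O(P_s^{-2\lambda}),
\]
while $|\ell(\log\varrho(\gamma))|=O(\epsilon(u_s))$. So Proposition \ref{prop:bounded} applies to $\ell$.

The basis $\bv$ is horizontal, so $X\mapsto X\bv$ identifies $\Hom(U,N_\E)\otimes\E^\ur$ with $N^d\otimes\E^\ur$, compatibly with $\nabla$. On this space define the linear form
\[
\beta(\mathbf x)=\ell\big(F^{-1}\alpha(\mathbf x)\big).
\]
It restricts to $\ell$ on $\End(V_0)$, and so induces an element of $D\otimes\E^\ur$. Put $\beta_n=\binom\nabla n\beta$ and $\alpha^{(j)}=\binom\nabla j\alpha$. The Leibniz rule gives
\[
\beta_n(\mathbf x)=\sum_{i+j=n}\ell\big(\partial_i(F^{-1})\,\alpha^{(j)}(\mathbf x)\big),\qquad \partial_jF=\alpha^{(j)}(\bv).
\]
The components of $\alpha^{(j)}$ lie in $N^\vee$, so are defined over $\E^\dagger$. Therefore $\delta(\partial_jF)=\alpha^{(j)}(\delta\bv)$, and Proposition \ref{prop:tail} yields
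\[
\eta_n=\beta_n(\delta\bv)=\sum_j\beta_n(X_j\bv)\,\xi_j .
\]
The $\eta_n$ are bounded, and the $\xi_j$ are independent over the complete field $\tE$. Hence each sequence $\beta_n(X_j\bv)$ is bounded. Also $\beta_n$ vanishes on $\End(V_0)$ for $n>0$, because $\beta$ takes constant values on these horizontal vectors. Thus the $\beta_n$ are bounded on a basis of $\mathcal X\otimes\tE$, and so are bounded in $D\otimes\E^\ur$.

The elements $x\in D\otimes\E^\ur$ for which $\binom\nabla nx$ is bounded form an $\E^\ur$-subspace, since $|\partial_nf|\le|f|$. This subspace contains the forms $\beta$, for all choices of $\ell$. It also contains the horizontal vectors $V_{-\lambda}(D)$. Together these span $D\otimes\E^\ur$.

By Theorem \ref{thm:inputs}(6), $\mathcal X/\mathcal B$ is the direct sum of its parts of slopes $0$ and $\lambda$. So there is a subobject $\mathcal Y\subset\mathcal X$ with $V(\mathcal Y)=\bar\fb\oplus\bar\g_\lambda$. Its preimage $\mathcal Z$ under the restriction map $\End(N_\E)\to\Hom(U,N_\E)$ satisfies
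\[
V(\mathcal Z)=\{X\in\End(V(N)):X|_{V_0}\in\bar\fb\oplus\bar\g_\lambda\}.
\]
This space contains the image of $\g_\lambda$. By Lemma \ref{lem:parabolic}(2) it is stable under bracketing with $\g_{-\lambda}$. Hence $\h_\lambda$ acts on $V_0$ through $\bar\fb$. The kernel $\h_{<\lambda}$ of $\fm\to\End(V_0)$ lies in $\fb$, so $\h_\lambda\subset\fb$.
\end{proof}

\subsection{Rescaling}\label{ss:rescaling}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $\fa=\fa_{\le1}$. It is filtered by the ideals $\fa_{\le\lambda}$, which are stable under $\Gamma$. Choose a complement $\mathfrak c_\lambda$ to $\fa_{<\lambda}$ in $\fa_{\le\lambda}$, and a lattice $\Lambda\subset\fa=\bigoplus\mathfrak c_\lambda$ that is a direct sum of lattices in the $\mathfrak c_\lambda$. Let $\Delta$ act on $\mathfrak c_\lambda$ by $q^\lambda$.

The lattices $\Delta^s\Lambda$ and $\Lambda(q^s)$ are contained in one another up to a power of $p$ independent of $s$. By Proposition \ref{prop:above}, the compact sets
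\[
\Omega_s=\Delta^{-s}\log\rho(\GG^{q^s})\subset\fa
\]
are uniformly bounded. We claim that there is an $a$ with $p^a\Lambda\subset\Omega_s$ for all large $s$. Since $\rho(\GG^u)$ is monotone in $u$, the theorem follows from this claim and Proposition \ref{prop:above}.

Call a set $\Omega$ a \emph{limit} if it is the Hausdorff limit of a subsequence of the $\Omega_s$. Every subsequence has a convergent subsequence, and the set of limits is compact. Since $[\fa_{\le\lambda},\fa_{\le\mu}]\subset\fa_{\le\min(\lambda,\mu)}$, there is a $c_0$ such that
\begin{equation}\label{powerful}
[\Delta^s\Lambda,\Delta^s\Lambda]\subset p^{s-c_0}\Delta^s\Lambda .
\end{equation}
So the Campbell--Hausdorff law, transported by $\Delta^{-s}$, converges to addition uniformly on bounded sets. Every limit is therefore a $\Z_p$-module.

We first show that the projection of a limit $\Omega$ to $\mathfrak c_\lambda\cong\fa_{\le\lambda}/\fa_{<\lambda}$ spans that space. This projection is a limit of the images of the sets $q^{-\lambda s}\log\rho(\GG^{q^s})$ in $\fa/\fa_{<\lambda}$, because their components in $\mathfrak c_\mu$ tend to $0$ for $\mu>\lambda$. Those images are $\Gamma$-stable. So the span of the projection is $\fb_0/\fa_{<\lambda}$ for some $\Gamma$-stable $\fb_0\subset\fa_{\le\lambda}$, and $\fb_0\otimes\Q_q$ satisfies the hypothesis of Proposition \ref{prop:below}. Hence $\fb_0=\fa_{\le\lambda}$.

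Next we show that $\Omega$ spans $\fa$. Suppose it is killed by a nonzero linear form $\sum\ell_\mu$, with $\ell_\mu\in\mathfrak c_\mu^\vee$. Let $\lambda$ be least with $\ell_\lambda\ne0$. As $\Delta^m\Omega_{s+m}\subset\Omega_s$, for each $m\ge0$ there is a limit $\Omega^{(m)}$ with $\Delta^m\Omega^{(m)}\subset\Omega$. It is killed by $\sum q^{(\mu-\lambda)m}\ell_\mu$. An accumulation point of the $\Omega^{(m)}$ is then a limit killed by $\ell_\lambda$, contradicting the previous paragraph.

If the claim were false, there would be a sequence $s_j\to\infty$ with $p^j\Lambda\not\subset\Omega_{s_j}$, along which $\Omega_{s_j}$ converges. The limit contains $p^a\Lambda$ for some $a$. For $s=s_j$ large, $\Omega_s$ therefore meets every coset of $p^{a+1}\Lambda$ in $p^a\Lambda$. By \eqref{powerful}, $\exp(p^a\Delta^s\Lambda)$ is a uniform pro-$p$ group, whose Frattini quotient is identified by the logarithm with $p^a\Delta^s\Lambda/p^{a+1}\Delta^s\Lambda$ \cite[Chapters 4 and 9]{DDMS}. Its intersection with $\rho(\GG^{q^s})$ is a closed subgroup surjecting onto this quotient, and so is the whole group. Thus $p^a\Lambda\subset\Omega_{s_j}$ for large $j$, a contradiction.
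\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{corB}]
Each $\Lambda(u)$ is a lattice in $\Lie(\Gamma)$, which gives the first claim. Under either additional hypothesis $\Lie(\Gamma)=\fa_\lambda$, and $\fa_\mu=0$ for $\mu<\lambda$. Then $\Lambda(p^{n/\lambda})$ and $\log\Gamma(n)$ both agree with $p^n\Lambda_\lambda$ up to bounded powers of $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Write $\asymp$ for equality up to factors bounded above and away from $0$. Consider a puncture with infinite inertia, and let $\mu$ be the least index with $\fa_\mu\ne0$ there. Theorem \ref{thmA} gives $\sup_{\gamma\in\GG^u}|\rho(\gamma)-1|\asymp u^{-\mu}$. The largest upper break at level $n$ is therefore $u_n\asymp p^{n/\mu}$. The order of the different, normalized on the base, lies between $(u_n+1)/2$ and $u_n+1$. At the other punctures it is bounded. The degree of the cover is $\asymp p^{ne}$, and the claim follows from Riemann--Hurwitz.
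\end{proof}

\section{Calculations in dimension one}

We prove Theorem \ref{thmC}. Let $M$ be the contravariant Dieudonn\'e isocrystal of $\mathscr X$, take $b=g$, and put $\lambda=1/g$. Then $V=V_0\oplus V_\lambda$, with summands of dimensions $h-g$ and $g$.

\subsection{The monodromy algebra}

\begin{lemma}\label{lem:simple}
If $\End(\mathscr X)=\Z_p$, then $\fs=[\g,\g]$ is absolutely simple and acts absolutely irreducibly on $V$.
\end{lemma}

\begin{proof}
By Dwork's trick \cite[\S6]{dJ}, over the Robba ring $M$ becomes the constant module attached to the special fiber, which is a simple isocrystal of slope $1/h$. Every object of $\CC$ therefore has a horizontal basis over the Robba ring. This has two consequences.

First, $M$ has no nonzero proper subspace stable under $\varphi$ and $\nabla$. The socle of $M$ in $\CC$ is such a stable subspace unless it equals $M$, so $V$ is semisimple. By de Jong's theorem \cite[Theorem 1.1 and Corollary 1.2]{dJ} and Galois descent, $\End_G(V)=\Q_q$. Thus $V$ is absolutely irreducible.

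Second, an object of $\CC$ of slope $0$ has finite monodromy by Theorem \ref{thm:inputs}(5), and the horizontal basis forces this monodromy to be trivial. The object is then trivial by Theorem \ref{thm:inputs}(4). In other words, $G$ is generated as a normal subgroup by the image of $\nu$.

It follows that $G$ is connected and reductive, and that every simple factor of $\fs\otimes\bar\Q_p$ is nontrivially graded. Now $V\otimes\bar\Q_p$ is a tensor product of nontrivial representations of these factors. As it has only two degrees, there is only one factor.
\end{proof}

\subsection{The Galois image}

\begin{proof}[Proof of Theorem \ref{thmC}]
The space $\fs_{-\lambda}\oplus\h_\lambda\oplus\fs_\lambda$ is an ideal of $\fs$, so $\h_\lambda=\fs_0$. By Theorem \ref{thmA} it suffices to prove that $\fs=\mathfrak{sl}(V)$.

By Lemma \ref{lem:simple}, both $V_0$ and $V_\lambda$ are absolutely irreducible under $\fs_0$, and $\fs_\lambda V_0=V_\lambda$ and $\fs_{-\lambda}V_\lambda=V_0$. If either summand is a line, it follows that $\fs_\lambda$ and $\fs_{-\lambda}$, which have the same dimension, are the full spaces $\Hom(V_0,V_\lambda)$ and $\Hom(V_\lambda,V_0)$. These generate $\mathfrak{sl}(V)$. So assume that both summands have dimension at least $2$, and that $\fs\ne\mathfrak{sl}(V)$.

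The irreducible representations of simple Lie algebras on which a cocharacter has exactly two weights are listed in \cite[1.3.9]{Deligne}. They are all minuscule. Except when the algebra is $\mathfrak{sl}(V)$, the Dynkin diagram of the centralizer of the cocharacter is obtained by removing an end vertex. Hence $\fa'=[\fa_\lambda,\fa_\lambda]$ is absolutely simple over $\Q_p$, and $V_0$ and $V_\lambda$ are nontrivial minuscule representations of it.

The action on $V_\lambda$ embeds $\fa'$ in the division algebra $D_g$, so $\fa'$ has no nonzero nilpotent elements. By Kneser's theorem \cite[Theorem 6.5]{PR}, $\fa'\cong\mathfrak{sl}_1(D')$ for a central division algebra $D'$ over $\Q_p$, of some index $n$. Its nontrivial minuscule representations are the exterior powers $\bigwedge^j$ with $0<j<n$. Such a representation is defined over $\Q_p$ only if $j[D']=0$ in the Brauer group \cite{Tits}. This never happens, because $[D']$ has order $n$. But $V_0$ is defined over $\Q_p$, through the factor $M_{h-g}(\Q_p)$ of $B$. This contradiction completes the proof.
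\end{proof}

\appendix
\section{Comparisons with earlier work}

\subsection{Determinant characters}

Let $\lambda_1<\dots<\lambda_r$ be the slopes of $M$, and put $\mu_j=\lambda_{j+1}-\lambda_j$. Let $\chi_j$ be the determinant of $\rho$ on $V_{\lambda_1}\oplus\dots\oplus V_{\lambda_j}$. Kramer-Miller \cite[Theorem 1.2]{KM}, working over a finite residue field, proves that the largest break of $\chi_j$ modulo $p^n$ is $O(p^{n/\mu_j})$.

This bound follows from Theorem \ref{thmA}. If $0<\mu<\mu_j$, then both $\g_\mu$ and $\g_{-\mu}$ preserve $V_{\lambda_1}\oplus\dots\oplus V_{\lambda_j}$, so their commutators have trace zero on it. In fact the breaks have exact order $p^{n/\mu}$, where $\mu$ is the least index for which this trace is nonzero on $\fa_\mu$. If there is no such index they are bounded.

For example, suppose that $\g\supset\mathfrak{sl}(V)$. For $j<r$ the breaks of $\chi_j$ then have order $p^{n/\mu_j}$. If $\dim V_{\lambda_j}>1$, the breaks of the projective representation on $V_{\lambda_j}$ have order $p^{n/\mu}$, where $\mu$ is the smallest gap adjacent to $\lambda_j$.

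\subsection{Exact formulas}

Gross \cite{Gross} treats one-dimensional formal modules whose height jumps by one. Chai \cite{Chai} and Phillips \cite{Phillips} allow larger jumps, and the latter proves a form of Sen's theorem in dimension one. Bhatnagar \cite{Bhatnagar} studies finite residue fields, and shows under hypotheses on the Frobenius eigenvalues that inertia has finite index in the unit-root monodromy at an isoclinic point.

In some of these special cases the breaks are known exactly. Similarly, \cite{KM} proves that the breaks of $\chi_j$ eventually obey periodic formulas when $M$ is irreducible with integer slopes, in the direction of Wan's genus stability conjecture \cite{Wan}. Theorem \ref{thmA} and Corollary \ref{corD} do not recover such exact formulas. They determine the filtration and the genus up to constant factors, in every rank and for all slopes.

\end{document}
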